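\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=0.9in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\nabla}
\newcommand{\p}{\partial}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Positive spectral and Bakry--\'Emery Ricci curvature]{Simply connected manifolds with positive spectral or Bakry--\'Emery Ricci curvature}
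\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the closed simply connected manifolds of dimension $n\geq5$ that carry a metric with
\[
\lambda_1(-\gamma\Delta+\Ric)>0,
\]
for $\gamma$ in an explicit interval around the splitting threshold $\frac4{n-1}$: they are exactly those that carry positive scalar curvature. For $\gamma>\frac4{n-2}$ there is no obstruction at all. A main ingredient is a surgery theorem that answers a question of Antonelli and Xu. We also prove that every closed simply connected manifold of dimension $n\geq5$ carries a metric and a function with $\Ric+\D^2f>0$. This gives a negative answer to a question of Wei and Wylie.
\end{abstract}

\maketitle

\section{Introduction}

By the theorems of Gromov--Lawson \cite{GL} and Stolz \cite{St}, a closed simply connected manifold of dimension $n\geq5$ has a metric of positive scalar curvature if and only if it is not spin, or it is spin with vanishing $\alpha$-invariant. The starting point of their work is that positive scalar curvature survives surgeries of codimension at least three \cite{GL,SY}. For positive Ricci curvature, neither a general surgery theorem nor a classification is known. In this paper we obtain both for positive Ricci curvature in the spectral sense, and we solve the corresponding existence problem for the Bakry--\'Emery Ricci tensor.

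We write $\Ric_g$ for the Ricci tensor of $(M^n,g)$, and $\Ric(x)$ for its lowest eigenvalue at $x$. For $\gamma>0$ let
\[
\lambda_1(-\gamma\Delta+\Ric):=\inf\Big\{\int_M\gamma|\D\varphi|^2+\Ric\cdot\varphi^2:\ \varphi\in C_c^\infty(M),\ \int_M\varphi^2=1\Big\}.
\]
We study the condition
\begin{equation}\label{eq:main}
\lambda_1(-\gamma\Delta+\Ric)>0,
\end{equation}
which becomes weaker as $\gamma$ increases.

Bounds of this type arise on stable minimal hypersurfaces and $\mu$-bubbles, and they retain much of the comparison geometry of Ricci curvature. For $\gamma\leq\frac{n-1}{n-2}$, Antonelli--Xu \cite{AX24} proved that a closed manifold with \eqref{eq:main} has finite fundamental group and obeys the sharp volume bound of Bishop. For $\gamma<\frac4{n-1}$, Antonelli--Pozzetta--Xu \cite{APX} and Catino--Mari--Mastrolia--Roncoroni \cite{CMMR} proved that a complete manifold with $\lambda_1\geq0$ and at least two ends splits isometrically. It is then natural to ask which manifolds satisfy \eqref{eq:main} in these ranges, and whether they all carry positive Ricci curvature. Set
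\[
\gamma_n:=\frac4{n-2+\sqrt{2(n-2)}}.
\]
For $n\geq5$ the relevant constants are ordered as follows, and the last inequality is strict if $n\geq6$:
\[
\gamma_n<\frac4{n-1}<\frac{4(n-1)}{n(n-2)}<\frac4{n-2}\leq\frac{n-1}{n-2}.
\]
Our first main result is the following classification.

\begin{theorem}\label{thm:class}
Let $M$ be a smooth closed simply connected manifold of dimension $n\geq5$.
\begin{enumerate}
\item Let $\gamma_n<\gamma\leq\frac{4(n-1)}{n(n-2)}$. Then $M$ has a metric satisfying \eqref{eq:main} if and only if it has a metric of positive scalar curvature, that is, if and only if $M$ is not spin or $\alpha(M)=0$.
\item Let $\gamma>\frac4{n-2}$. Then $M$ has a metric satisfying \eqref{eq:main}.
\end{enumerate}
\end{theorem}

Item (1) relies on the following surgery theorem, which makes no assumption on the geometry of the sphere or on its framing.

\begin{theorem}\label{thm:surgery}
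Let $3\leq q\leq n-1$, $\lambda\in\R$, and
\begin{equation}\label{eq:range}
\gamma>\frac4{n-2+\sqrt{(q-1)(n-2)}}.
\end{equation}
Let $(M^n,g)$ be complete with $\lambda_1(-\gamma\Delta+\Ric)>\lambda$, and let $M'$ be obtained from $M$ by a surgery of codimension $q$. Then $M'$ has a complete metric with $\lambda_1(-\gamma\Delta+\Ric)>\lambda$. It can be chosen equal to $g$ outside any given neighborhood of the surgery sphere.
\end{theorem}

Antonelli--Xu \cite{AX25} proved the statement for connected sums in the sharp range $\gamma>\frac{n-1}{n-2}$, and asked whether surgeries of codimension $q\geq3$ are possible when $\gamma>\frac{q-1}{q-2}$. The right-hand side of \eqref{eq:range} is at most $1$, so the answer is yes. More is true: that number is always below $\frac4{n-1}$, so surgery is possible in a range where connected sums are forbidden and the splitting theorem holds.

Our second main result concerns the Bakry--\'Emery tensor $\Ric_f:=\Ric_g+\D^2f$. It is linked to \eqref{eq:main} by a conformal change, which produces $\Ric_f>0$ when $\gamma<\frac1{n-2}$; see \cite{CMT,CMMR}. Wei--Wylie \cite[Question 7.5]{WW} asked whether a closed manifold with $\Ric_f>0$ must admit a metric of positive Ricci curvature.

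\begin{theorem}\label{thm:BE}
Every smooth closed simply connected manifold of dimension $n\geq5$ has a metric $g$ and a smooth function $f$ with $\Ric_g+\D^2f>0$.
\end{theorem}

So the answer is no, and not even positive scalar curvature follows. The closest earlier work we know is by Reiser--Tripaldi \cite{RT}. They proved surgery results for $\Ric_f>0$ under geometric assumptions along the sphere, and deduced Theorem \ref{thm:BE} for spin $5$-manifolds. Through a construction of Lott \cite{Lo}, Theorem \ref{thm:BE} also has a consequence for the usual Ricci tensor.

\begin{corollary}\label{cor:stable}
Let $M$ be a smooth closed simply connected manifold of dimension $n\geq5$. Then $M\times S^k$ has a metric of positive Ricci curvature for all large $k$. Moreover, the projection onto $M$ can be made a Riemannian submersion.
\end{corollary}

We make two comments on the scope of these results; details are in Section \ref{sec:sharp}.
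\begin{enumerate}
\item Theorem \ref{thm:surgery} is false for $q=2$ and for $q=n$. Theorems \ref{thm:class} and \ref{thm:BE} are false without an assumption on the fundamental group.
\item The constant $\frac4{n-2}$ is optimal up to a factor $1-\frac1n$, in every dimension where $\alpha$ can be nonzero. We do not decide whether manifolds with $\alpha\neq0$ satisfy \eqref{eq:main} in the remaining interval, and we give no classification for $\gamma\leq\gamma_n$.
\end{enumerate}

Let us describe the ideas. Sha--Yang \cite{ShY91} constructed a handle $D^{p+1}\times S^{q-1}$ of positive Ricci curvature, which can be glued in when the surgery sphere $S^p$ is very small compared to its normal disc. A general surgery requires the opposite proportion. To reverse it, we insert a long region with metric
\[
dt^2+\theta^2t^{2a}g_{S^{q-1}}+t^{2b}g_{S^p},\qquad a>b>1,\qquad \theta\ll1.
\]
Here $S^p$ grows faster than the distance $t$. The sphere $S^{q-1}$ grows even faster, but it starts so small that its own curvature dominates in its directions. Its growth increases the Hardy constant of the region, and under \eqref{eq:range} this pays for the negative curvature in the other directions. The handle is then attached using a supersolution that blows up along $S^p$, an idea that appears for points in \cite{AX25}.

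The same mechanism applies to bundles whose fiber has positive Ricci curvature. On the base we use a steep conformal factor built from a Morse function, corrected by a small cigar at each critical point. This produces enough bordism classes to run the argument of Gromov--Lawson and Stolz. When the fiber is a point it gives Theorem \ref{thm:class}(2).

For Theorem \ref{thm:BE}, note that on a collar with increasing slices, a steep convex function dominates any curvature. Hence a convex boundary can be given an arbitrary metric, at the price of a large gradient of $f$. Increasing paths of metrics are used in a similar way for scalar curvature in \cite{SWW}. In dimension at least three, a long paraboloid absorbs an arbitrarily large gradient, as Bryant's steady soliton does. This lets us attach any handle of index at least three while keeping the boundary convex.
\smallskip

\textbf{Organization.} Section \ref{sec:prelim} contains three auxiliary lemmas. Theorems \ref{thm:surgery}, \ref{thm:class} and \ref{thm:BE} are proved in Sections \ref{sec:surgery}, \ref{sec:class} and \ref{sec:BE}, respectively. Section \ref{sec:sharp} gives examples.

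\section{Preliminaries}\label{sec:prelim}

We denote by $g_{S^k}$ the unit round metric. The second fundamental form $\II$ of a boundary is taken with respect to the outer normal $\nu$, and is positive for a Euclidean ball. For a metric $g$ and a smooth function $v$, set
\[
\cR(g,v):=\Ric_g-\gamma\big(\Delta v+|\D v|^2\big)g .
\]
Both $\cR$ and $\Ric_f$ are unchanged when $g$ is multiplied by a constant, or a constant is added to the function. With $u=e^v$, the inequality $\cR(g,v)\geq\lambda g$ means $-\gamma\Delta u+\Ric\cdot u\geq\lambda u$, and so it implies $\lambda_1\geq\lambda$. Conversely, if $\lambda_1>\lambda$, there is a smooth $v$ with $\cR(g,v)>\lambda g$. Indeed, a positive $C^2$ strict supersolution is given by the first eigenfunction if $M$ is closed, and by \cite{FCS} otherwise, and it can be smoothed.

The first lemma is a weighted form of Perelman's gluing \cite{Pe}; for $\Ric_f$ see also \cite{RT}.

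\begin{lemma}\label{lem:glue}
Let $(M_1,g_1)$ and $(M_2,g_2)$ be glued by an isometry along compact boundary components $S$, with $\II_1+\II_2>0$. Let $f_i\in C^\infty(M_i)$ agree on $S$. Assume one of the following:
\begin{enumerate}
\item $\Ric_{f_i}>0$ on $M_i$, and $\p_{\nu_1}f_1+\p_{\nu_2}f_2\leq0$ on $S$;
\item $\cR(g_i,f_i)>0$ on $M_i$, and $\p_{\nu_1}f_1+\p_{\nu_2}f_2\geq0$ on $S$.
\end{enumerate}
Then the metric and the function can be smoothed in an arbitrarily small neighborhood of $S$, keeping $\Ric_f>0$, respectively $\cR>0$.
\end{lemma}

\begin{proof}
In Fermi coordinates $g=dt^2+g_t$, with $t>0$ in $M_2$. The pair $P=(g_t,f)$ is continuous, and $\p_tP$ jumps at $t=0$ by
\[
J=(-2\Sigma,\,j),\qquad \Sigma:=\II_1+\II_2,\qquad j:=-\p_{\nu_1}f_1-\p_{\nu_2}f_2 .
\]
On $\{|t|\leq\eps\}$ add $\frac{(\eps-|t|)^2}{4\eps}J$ to $P$. The new pair is $C^1$ and piecewise smooth. On $\{|t|\leq\eps\}$ its second $t$-derivative is $\frac J{2\eps}+O(1)$, and all its other derivatives of order at most two are bounded as $\eps\to0$. So in this region
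\[
\Ric_g=\frac1{2\eps}\big((\operatorname{tr}\Sigma)\,dt^2+\Sigma\big)+O(1),\qquad \D^2f=\frac j{2\eps}\,dt^2+O(1),
\]
and the relevant tensor is positive for small $\eps$. Fix such an $\eps$, and mollify in $t$ near $t=0,\pm\eps$. The $1$-jets converge uniformly, and the second derivatives are within $o(1)$ of convex combinations of their one-sided values. Both tensors are affine in the second derivatives, so they stay positive.
\end{proof}

The next lemma is standard; compare \cite{Lo}.

\begin{lemma}\label{lem:fiber}
Let $E\to B$ be a bundle over a closed manifold, whose fiber $(F^k,g_F)$ is closed with positive Ricci curvature, and whose structure group is $\operatorname{Isom}(F)$. Suppose that a metric $g_B$ and functions $\psi>0$ and $v$ on $B$ satisfy
\begin{equation}\label{eq:base}
\Ric_{g_B}-k\frac{\D^2\psi}\psi-\gamma\big(\Delta v+k\langle\D\log\psi,\D v\rangle+|\D v|^2\big)g_B>0 .
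\end{equation}
Fix a principal connection, and let $g_\eps=g_B+\eps^2\psi^2g_F$ be the associated metric on $E$. Then $\cR(g_\eps,v)>0$ for small $\eps$.
\end{lemma}

\begin{proof}
For a warped product, the horizontal part of $\cR(g_\eps,v)$ is the tensor in \eqref{eq:base}. The mixed part vanishes, and the vertical part is at least $c\eps^{-2}-C$ on unit vectors, with $c>0$. In general, $\psi^{-2}g_\eps$ is the canonical variation of a submersion with totally geodesic fibers. By O'Neill's formulas \cite[9.70]{Be}, its Ricci tensor and the Hessians of functions pulled back from $B$ differ from those of the product by $O(\eps)$, in orthonormal frames. By the formula for a conformal change, $\cR(g_\eps,v)$ differs from its warped product value by $O(\eps)$.
\end{proof}

The last lemma puts a pair $(g,v)$ in a standard form near a submanifold. It holds for every $\gamma>0$.

\begin{lemma}\label{lem:normal}
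Suppose $\cR(g,v)>\lambda g$ on $M$. Let $X\subset M$ be a compact submanifold without boundary, of codimension $q\geq3$, with an orthonormal framing of its normal bundle. Use the normal exponential map to get coordinates $(x,y)\in X\times\R^q$ near $X$, and set $r=|y|$ and $\beta=\frac{q-2}2$. Let $h$ be any metric on $X$.

Then there is a pair $(g',v')$ on $M\setminus X$ with $\cR(g',v')>\lambda g'$, which equals $(g,v)$ outside a prescribed neighborhood of $X$, and such that
\begin{equation}\label{eq:standard}
g'=h+dr^2+r^2g_{S^{q-1}},\qquad v'=-\beta\log r\qquad\text{for all small }r>0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $L=-\gamma\Delta+\Ric-\lambda$ and $u=e^v$, so that $Lu>0$. Since $\Delta r=\frac{q-1}r+O(1)$, we have
\[
L(ur^{-\beta})=ur^{-\beta-2}\big(\gamma\beta^2+O(r)\big),
\]
which is positive for $r\leq r_1$ if $r_1$ is small. Let $\chi\geq0$ be a cutoff supported in $\{r<r_1\}$ and equal to $1$ near $X$. For small $\eps>0$, the function $u_1=u(1+\eps\chi r^{-\beta})$ satisfies $Lu_1>0$ on $M\setminus X$. Near $X$ we have $\log u_1=-\beta\log r+w$, where $w=v+\log(\eps+r^\beta)$. The function $w$ is bounded, and $r|\p w|+r^2|\p^2w|=O(r^{1/2})$. Here $\p$ denotes coordinate derivatives in $(x,y)$, in a finite atlas of $X$.

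For large $N$, choose $\zeta=\zeta(r)\in[0,1]$ with $\zeta=1$ for $r\geq e^{-N}$, $\zeta=0$ for $r\leq e^{-2N}$, and $r|\zeta'|+r^2|\zeta''|\leq C/N$. Keep the pair $(g,\log u_1)$ outside $\{r\leq e^{-N}\}$, and inside this set define
\[
g'=\zeta g+(1-\zeta)(h+|dy|^2),\qquad v'=-\beta\log r+\zeta w .
\]
The metrics $g'$ are uniformly equivalent to $g$, and the $yy$-block of their inverse is the identity up to $O(r)$. Moreover,
\[
r|\p g'|+r^2|\p^2g'|+r|\p(\zeta w)|+r^2|\p^2(\zeta w)|\leq C/N\qquad\text{on }\{r\leq e^{-N}\}.
\]
Hence $r^2\Ric_{g'}=O(1/N)$ and $r^2(\Delta v'+|\D v'|^2)=-\beta^2+O(1/N)$ there. For large $N$ this gives $\cR(g',v')\geq\frac12\gamma\beta^2r^{-2}g'>\lambda g'$.
\end{proof}

\section{The surgery theorem}\label{sec:surgery}

Let $p=n-q$ and $\beta=\frac{q-2}2$. We consider pairs of the form
\[
g=dt^2+A(t)^2g_{S^{q-1}}+B(t)^2g_{S^p},\qquad v=v(t).
\]
A dot denotes $t\frac d{dt}$. Define
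\[
a=\frac{\dot A}A,\qquad b=\frac{\dot B}B,\qquad z=-\dot v,\qquad s=(q-1)a+pb-1,\qquad Q=\gamma(\dot z+zs-z^2).
\]
The slices have mean curvature $(s+1)/t$, so $Q=-\gamma t^2(\Delta v+|\D v|^2)$. The tensor $t^2\cR(g,v)$ is diagonal. Its eigenvalues along $\p_t$, $S^p$ and $S^{q-1}$ are
\begin{equation}\label{eq:eigen}
\begin{alig}
\end{alig}
\end{equation}
\vspace{-30pt}
\begin{align*}
E_t&=Q-(q-1)(\dot a+a^2-a)-p(\dot b+b^2-b),\\
E_B&=Q-\dot b-bs+(p-1)t^2/B^2,\\
E_A&=Q-\dot a-as+(q-2)t^2/A^2 .
\end{align*}
We call the pair \emph{conical of slope $\theta$} on an interval if $(a,b,z)=(1,0,\beta)$ and $A=\theta t$ there. In that case $s=q-2$ and $Q=\gamma\beta^2$. Up to normalization, \eqref{eq:standard} is conical of slope $1$.

\begin{lemma}\label{lem:open}
For each $\theta\in(0,1)$ there is $L>0$ with the following property. A pair that is conical of slope $\theta$ near $t_1$ can be continued over $[t_1,e^Lt_1]$, with $B$ constant, so that it ends conical of slope $1$ and $E_t,E_B,E_A\geq\frac12\gamma\beta^2$. The same holds if $S^p$ is replaced by a flat torus or a point.
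\end{lemma}

\begin{proof}
Keep $b=0$ and $z=\beta$, and let $a=1+\xi(\log t)$. Here $\xi\geq0$ is a compactly supported function with integral $\log(1/\theta)$. Then $A/t$ increases from $\theta$ to $1$. Since $t^2/A^2\geq1$, all three eigenvalues are at least $\gamma\beta^2-O(\|\xi\|_{C^1})$, even without the term $(p-1)t^2/B^2$. It remains to spread $\xi$ over a long enough interval.
\end{proof}

\begin{proposition}\label{prop:handle}
Assume $3\leq q\leq n-1$ and \eqref{eq:range}. There is $c>0$ such that, for arbitrarily small values of $r_*>0$, there is a smooth pair $(g,v)$ on $D^{p+1}\times S^{q-1}$ with
\[
\cR(g,v)\geq c\,r_*^{-2}g,
\]
which near the boundary has the form \eqref{eq:standard} with $h=g_{S^p}$ and $r\leq r_*$, the boundary being $\{r=r_*\}$.
\end{proposition}

\begin{proof}
The eigenvalues $E_t$ and $E_B$ do not change when $A$ is multiplied by a constant. We arrange their positivity first, and choose that constant at the end.
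\smallskip

\emph{Step 1: the core.} We use warping functions of the type introduced in \cite{ShY91}. Let $A_0$ solve
\[
A_0''=qA_0^{-2q-1},\qquad A_0(0)=1,\qquad A_0'(0)=0,
\]
so that $(A_0')^2=1-A_0^{-2q}$. Set $A=\theta A_0$, $B=A_0'/q$ and $v=-\beta\log A_0$. Then $A$ and $v$ are even, $B$ is odd, and $B'=A_0^{-2q-1}$. So this pair is smooth on $\R^{p+1}\times S^{q-1}$. With $\kappa:=qA_0^{-2q-2}$ we have
\[
\frac{A''}A=\frac{A'B'}{AB}=\kappa,\qquad \frac{B''}B=-(2q+1)\kappa .
\]
Thus the Ricci curvature along $\p_t$ and along $S^p$ is at least $(q+2)\kappa>0$. Also
\[
-\Delta v-|\D v|^2=\beta(p+1)\kappa+\beta^2(A'/A)^2>0,
\]
so $\cR$ is positive in these directions.

As $t\to\infty$ we have $A_0=t+O(1)$. Hence $(a,b,z)\to(1,0,\beta)$ and $(\dot a,\dot b,\dot z)\to0$. Fix a large $T_0$, and use a cutoff on $[T_0/2,T_0]$ to make $(a,b,z)=(1,0,\beta)$ near $T_0$. By \eqref{eq:eigen}, $E_t,E_B\geq\frac12\gamma\beta^2$ on this interval.
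\smallskip

\emph{Step 2: a segment of power laws.} Set
\[
\omega=\sqrt{\frac{n-2}{q-1}}\geq1,\qquad s_*=n-2+(q-1)\omega,
\]
so that \eqref{eq:range} reads $\gamma>4/s_*$. For a constant $b\in[0,1]$, take
\begin{equation}\label{eq:segment}
a=1+\omega b,\qquad z=s/2 .
\end{equation}
For $b=0$ this gives $(a,b,z)=(1,0,\beta)$. In general $Q=\gamma s^2/4$ and $s=s_*b+(q-2)(1-b)$. In particular $s>0$ and $bs\leq s^2/s_*$. Furthermore,
\begin{align*}
(q-1)(a^2-a)+p(b^2-b)-bs&=b\big[(q-1)(\omega-1)(1+\omega b)-(p-1)\big]\\
&\leq b\big[(q-1)(\omega^2-1)-(p-1)\big]=0 .
\end{align*}
Therefore, discarding the term $(p-1)t^2/B^2$,
\[
E_t,\ E_B\ \geq\ \frac{\gamma s^2}4-bs\ \geq\ \Big(\frac\gamma4-\frac1{s_*}\Big)s^2>0 .
\]
By continuity there are $b_*>1$ and $\delta>0$ with the following property. If $b(t)\in[0,b_*]$ satisfies $|\dot b|\leq\delta$, and $a,z$ are given by \eqref{eq:segment}, then $E_t,E_B\geq\delta$.
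\smallskip

\emph{Step 3: assembling.} Continue the core beyond $T_0$ using \eqref{eq:segment}, with $|\dot b|\leq\delta$. In the variable $\log t$, first raise $b$ from $0$ to $b_*$, then keep $b=b_*$ on an interval of length $\ell$, and then lower $b$ to $0$. The two transitions are fixed independently of $\ell$. At the final time $T_1$ the pair is conical, and
\[
\frac{A(T_1)}{T_1}=C_1\theta e^{\omega b_*\ell},\qquad \frac{B(T_1)}{T_1}=C_2e^{(b_*-1)\ell},
\]
with $C_1,C_2>0$ independent of $\ell$ and $\theta$.

On $[T_0,T_1]$ we have $|Q-\dot a-as|\leq C_3$, independently of $\ell$. Fix $\theta_0\in(0,1)$ with $(q-2)\theta_0^{-2}\geq C_3+1$, and choose $\theta=\theta(\ell)$ so that $A(T_1)/T_1=\theta_0$. Since $a\geq1$, the ratio $A/t$ is nondecreasing on $[T_0,T_1]$. Thus $A/t\leq\theta_0$ and $E_A\geq1$ there. On the core, the eigenvalue of $\cR$ along $S^{q-1}$ is $(q-2)/A^2$ plus a bounded function independent of $\theta$. Since $\theta(\ell)\to0$, it is at least $1$ for large $\ell$.

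Finally, apply Lemma \ref{lem:open} with slope $\theta_0$, and let $T=e^LT_1$. Note that $L$ does not depend on $\ell$. On all of $\{t\leq T\}$ we have $\cR\geq cT^{-2}g$, with $c>0$ independent of $\ell$. Multiply $g$ by $B(T)^{-2}$, set $r=t/B(T)$, and add a constant to $v$. This gives the required pair, with
\[
r_*=\frac T{B(T)}=C_2^{-1}e^Le^{-(b_*-1)\ell},
\]
which tends to $0$ as $\ell\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surgery}]
Choose $\lambda'>\lambda$ and a smooth $v$ with $\cR(g,v)>\lambda'g$. After an isotopy, the surgery is given by an orthonormal normal framing of an embedded sphere $X=S^p$. Apply Lemma \ref{lem:normal} with $h=g_{S^p}$. In Proposition \ref{prop:handle}, take $r_*$ so small that \eqref{eq:standard} holds for $r\leq2r_*$ and $cr_*^{-2}>\lambda'$. Replace $\{r<r_*\}$ by the handle. The result is a smooth complete metric on $M'$ and a function for which $\cR$ is bounded below by $\lambda'$.
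\end{proof}

\section{The classification}\label{sec:class}

By a \emph{cap} we mean one of the following manifolds:
\[
Z=D^m\quad(m\geq2),\qquad\qquad Z=(S^2\times D^{m-2})/\iota\quad(m\geq4).
\]
Here $\iota$ acts by the antipodal map on $S^2$ and by a reflection on $D^{m-2}$. The second cap is orientable and retracts to $\mathbb{RP}^2$. In both cases $\p Z$ is connected and $\pi_1(\p Z)\to\pi_1(Z)$ is onto. We call a closed manifold \emph{good} if it is obtained from a cap by attaching handles of index at least $2$.

Given constants $\kappa_1,\kappa_2,\kappa_3>0$, a metric $h$ and a function $\sigma$, define
\[
\cT(h,\sigma):=\Ric_h-\kappa_1\D^2\sigma+\big(\kappa_2\Delta\sigma+\kappa_3|\D\sigma|^2\big)h .
\]

\begin{proposition}\label{prop:morse}
On every good manifold $B^m$ there is a pair $(h,\sigma)$ with $\cT(h,\sigma)>0$.
\end{proposition}

\begin{proof}
We use the following observation twice. On a product cylinder with nonnegative Ricci curvature, let $\sigma$ depend only on the axial coordinate, with derivative $w>0$. Then
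\begin{equation}\label{eq:cyl}
\cT\geq\big(\kappa_3w^2-(\kappa_1+\kappa_2)|w'|\big)h .
\end{equation}
So on a long enough cylinder we can pass from any constant positive value of $w$ to any other, keeping $\cT>0$.
\smallskip

\emph{Step 1: a model for the critical points.} For $2\leq j\leq m$, consider on $\R^j$ the cigar metric $h_c=dr^2+\rho^2g_{S^{j-1}}$ with $\rho=\tanh r$, and the function $\sigma_c=\eps\log\cosh r$. Then
\begin{equation}\label{eq:cigar}
\Ric_{h_c}\geq2\rho'h_c,\qquad \D^2\sigma_c=\eps\rho'h_c,\qquad |\D\sigma_c|=\eps\rho,\qquad \rho'+\rho^2=1 .
\end{equation}
Fix $\eps>0$ with $\eps(\kappa_1+m\kappa_2)\leq\frac12$. On the product with flat $\R^{m-j}$, all eigenvalues of $\cT$ are at least $\kappa_2j\eps\rho'+\kappa_3\eps^2\rho^2$, which has a positive lower bound.

As $r\to\infty$, the functions $(\rho,\sigma_c')$ converge smoothly to $(1,\eps)$. So far out we can cut off to an exact cylinder with $w=\eps$. Use \eqref{eq:cyl} to raise $w$ to a large constant $w_0$. Then let $\rho$ pass from the constant $1$ to a function of slope $1$, along a fixed convex profile. On this last, unbounded region $\cT\geq\kappa_3w_0^2-C(1+w_0)$, which is positive for large $w_0$.

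After a radial change of coordinates, we have a rotationally symmetric metric $h_1$ and a radially nondecreasing function $\sigma_1$ on $\R^j$ such that
\[
\cT(|dx|^2+h_1,\sigma_1)\geq\delta\,(|dx|^2+h_1)\quad\text{on }\R^{m-j}\times\R^j,\qquad\delta>0.
\]
Outside a compact subset of $\R^j$, we have $h_1=|dy|^2$ and $\sigma_1=w_0|y|+\text{const}$.
\smallskip

\emph{Step 2: the complement of the cap.} Let $W=B\setminus\operatorname{int}Z$. Turning the handles upside down gives a Morse function $\phi\leq0$ on $W$, with $\p W=\{\phi=0\}$ a regular level, all of whose critical points have index at most $m-2$. After multiplying $\phi$ by a constant, there are disjoint charts $\{|x|^2+|y|^2<4\}\Subset\operatorname{int}W$ around the critical points in which
\[
\phi=\text{const}-|x|^2+|y|^2,\qquad (x,y)\in\R^{m-j}\times\R^j,\quad j\geq2 .
\]
Fix a metric $h_*$ that is Euclidean in these charts and equals $d\phi^2+h_{\p Z}$ near $\p W$. Here $h_{\p Z}$ is $g_{S^{m-1}}$, or the quotient of $g_{S^2}+g_{S^{m-3}}$.

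Let $\mu$ be large and $\Lambda=\mu^{3/2}$. In each chart, let $\chi\in[0,1]$ be a fixed compactly supported cutoff equal to $1$ on the unit ball. Let $h_1^\mu$ be the metric whose coefficients at $y$ are those of $h_1$ at $\mu y$. Define
\[
h=\chi\,(|dx|^2+h_1^\mu)+(1-\chi)h_*,\qquad \sigma=\Lambda\phi+\chi\,\sigma_1(\mu y),
\]
and set $(h,\sigma)=(h_*,\Lambda\phi)$ outside the charts. The metrics $h$ are uniformly equivalent to $h_*$. For $i=1,2$, the $i$-th derivatives of $h$ and of $\chi\,\sigma_1(\mu y)$ are $O(\mu^i)$.

Outside the unit balls $|d\phi|$ is bounded below. So the eigenvalues of $\cT$ are at least $c\Lambda^2-C(\Lambda\mu+\mu^2)$ there, which is positive for large $\mu$.

Inside a unit ball, $(h,\sigma_1(\mu y))$ is the model of Step 1 scaled by $\mu^{-1}$. Its tensor $\cT$ is therefore at least $\delta\mu^2h$. Adding $\Lambda\phi$ can only increase the gradient term, since $\langle\D\phi,\D\sigma_1(\mu y)\rangle\geq0$. The Christoffel symbols of $h$ are $O(\mu)$ and involve only $y$-indices. They are supported in $\{|y|\leq C/\mu\}$, where $\p_y\phi=O(1/\mu)$. Hence $|\D^2\phi|\leq C$, and $\cT\geq(\delta\mu^2-C\Lambda)h>0$ for large $\mu$.
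\smallskip

\emph{Step 3: the cap.} Consider the cigar on $\R^m$, or the product of the unit $S^2$ with the cigar on $\R^{m-2}$, together with the function $-\sigma_c$. By \eqref{eq:cigar}, the eigenvalues of $\cT$ are at least $\rho'+\kappa_3\eps^2\rho^2$ along the cigar, and at least $\frac12$ along $S^2$. Cut off to an exact cylinder as before, and divide by $\iota$ in the second case. This gives a pair on $Z$ with a cylindrical end over $(\p Z,h_{\p Z})$, on which $\sigma$ increases inward with slope $\eps$. Near $\p W$, the function $\sigma$ increases outward with slope $\Lambda$. Join the two pieces by \eqref{eq:cyl}, adding a constant to $\sigma$ on $Z$.
\end{proof}

\begin{theorem}\label{thm:bundle}
Let $n\geq3$ and let $E^n\to B$ be a bundle over a good manifold. Assume that the fiber $F^k$ is a point, or a closed manifold of positive Ricci curvature on which the structure group acts by isometries. If
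\[
\gamma>\frac4{n-2+\sqrt{k(n-2)}},
\]
then $E$ has a metric satisfying \eqref{eq:main}.
\end{theorem}

\begin{proof}
Let $m=n-k$. Set $a=1+\sqrt{(n-2)/k}$ if $k>0$, and $a=0$ if $k=0$. Let
\[
s=m-2+ka=n-2+\sqrt{k(n-2)},
\]
so that $\gamma s>4$. Given $(h,\sigma)$ on $B$, take
\[
g_B=e^{2\sigma}h,\qquad \psi=e^{a\sigma},\qquad v=-\tfrac s2\,\sigma .
\]
In the next three formulas, the left-hand sides refer to $g_B$ and the right-hand sides to $h$:
\begin{align*}
\Ric_{g_B}&=\Ric_h-(m-2)(\D^2\sigma-d\sigma^2)-\big(\Delta\sigma+(m-2)|\D\sigma|^2\big)h,\\
\psi^{-1}\D^2\psi&=a\D^2\sigma+(a^2-2a)\,d\sigma^2+a|\D\sigma|^2h,\\
\big(\Delta v+k\langle\D\log\psi,\D v\rangle+|\D v|^2\big)g_B&=-\Big(\frac s2\Delta\sigma+\frac{s^2}4|\D\sigma|^2\Big)h .
\end{align*}
So the tensor in \eqref{eq:base} equals
\[
\Ric_h-s\D^2\sigma+\Big[\Big(\frac{\gamma s}2-1\Big)\Delta\sigma+s\Big(\frac{\gamma s}4-1\Big)|\D\sigma|^2\Big]h+\big(n-2-k(a-1)^2\big)d\sigma^2 .
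\]
The last term is nonnegative. The rest is $\cT(h,\sigma)$ for positive constants $\kappa_i$, and it can be made positive by Proposition \ref{prop:morse}. If $k=0$ we are done. Otherwise apply Lemma \ref{lem:fiber}.
\end{proof}

In dimensions $8$, $9$ and $10$ we need one more construction.

\begin{lemma}\label{lem:HP}
Let $\gamma>0$ and $d\in\{0,1,2\}$. Let $N^{8+d}$ be a closed connected spin manifold satisfying \eqref{eq:main}, and let $X$ be a $d$-torus with any orientation and spin structure. Then the spin bordism class $[N]+[X\times\HP^2]$ has a connected representative satisfying \eqref{eq:main}.
\end{lemma}

\begin{proof}
Embed $X$ in a ball of $N$ with trivial normal bundle. Twisting the framing by a map $X\to SO(8)$, we can make it induce the given spin structure. Let $P=\HP^2\setminus\operatorname{int}D^8$. Replacing $X\times D^8$ by $X\times P$ gives a connected manifold $N'$ in the required class.

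By Burdick \cite{Bu}, $P$ has a metric of positive Ricci curvature whose boundary is a strictly convex unit round sphere. Choose $\theta\in(0,1)$ smaller than its principal curvatures. Attach to $P$ the cone $dt^2+\theta^2t^2g_{S^7}$, $t\geq1/\theta$, with $v=-3\log(\theta t)$. On $P$ take $v=\log(1+\eps w)$, where $\Delta w=-1$ and $w|_{\p P}=0$. After taking the product with a flat metric on $X$, both pieces have $\cR>0$, and Lemma \ref{lem:glue}(2) applies for small $\eps$.

By Lemma \ref{lem:open} with $q=8$, we can continue until the cone has slope $1$. Scaling down the $8$-dimensional factor, we get a pair on $X\times P$ that ends in the form \eqref{eq:standard} at an arbitrarily small radius. By Lemma \ref{lem:normal} it can be inserted in $N$.
\end{proof}

We use the following two results from bordism theory.
\begin{enumerate}
\item[(S)] (Stolz \cite{St}, Kreck--Stolz \cite{KS}.) A closed spin manifold with $\alpha=0$ is spin bordant to the total space of an $\HP^2$-bundle over a closed spin manifold, with structure group $G=\operatorname{Isom}(\HP^2)=PSp(3)$.
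\item[(F)] (F\"uhring \cite{Fu}.) A closed oriented manifold of dimension at least $5$ is oriented bordant to the total space of a $\CP^2$-bundle over a closed oriented manifold, with structure group $G=\operatorname{Isom}(\CP^2)=PU(3)\rtimes\Z_2$.
\end{enumerate}
In both cases, the class of the total space depends only on the bordism class of the classifying map $B\to BG$.

\begin{proof}[Proof of Theorem \ref{thm:class}]
A closed simply connected manifold of dimension at least $5$ has a handle decomposition with one $0$-handle and no $1$-handles \cite[Theorem 8.1]{Mi}. So it is good, and item (2) is the case $k=0$ of Theorem \ref{thm:bundle}.

We turn to item (1). Since $\mathrm{Scal}\geq n\,\Ric$, condition \eqref{eq:main} implies $\lambda_1(-n\gamma\Delta+\mathrm{Scal})>0$. If $n\gamma\leq\frac{4(n-1)}{n-2}$, the conformal Laplacian is then positive, and a conformal metric has positive scalar curvature. If $M$ is spin, positive scalar curvature implies $\alpha(M)=0$ by \cite{Hi}.

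It remains to prove \eqref{eq:main}, for every $\gamma>\gamma_n$, when $M$ is not spin or $\alpha(M)=0$. Below, ``bordism'' means spin bordism if $M$ is spin, and oriented bordism otherwise.
\smallskip

\emph{Step 1: $M$ is bordant to a connected manifold $N$ satisfying \eqref{eq:main}.} Let $B^m\to BG$ be given by (S) or (F), and first assume $m\geq4$. We change $B$ within its bordism class over $BG$ so that it becomes good.

In case (S), let $Z=D^m$, with the constant map to $BG$. In case (F), let $Z$ be the second cap, with the map $Z\to B\Z_2\to BG$ given by complex conjugation. In both cases $\pi_1(\p Z)\to\pi_1(BG)$ is onto. Add to $B$ the null-bordant manifold $\p(Z\times[0,1])$ and take connected sums. We may thus assume that $B$ is connected and contains $Z$. Then $B$ is obtained from $Z$ by attaching handles of positive index.

The union of $Z$ and the $1$-handles is a boundary connected sum of $Z$ with copies of $S^1\times D^{m-1}$. By sliding one foot of each $1$-handle around a loop in $\p Z$, we can make the core circles null-homotopic in $BG$. Perform surgery on these circles, using the framing compatible with the spin structure in case (S). This preserves the bordism class over $BG$. It replaces each $S^1\times D^{m-1}$ by $D^2\times S^{m-2}$, hence each $1$-handle by a handle of index $m-2\geq2$. So the new base is good. Theorem \ref{thm:bundle} applies with $k=8$ or $k=4$, since its threshold is then below $\gamma_n$.

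Now assume $m\leq3$. If $M$ is not spin, then $n\leq7$. We have $\Omega^{SO}_6=\Omega^{SO}_7=0$, and $\Omega^{SO}_5=\Z_2$ is generated by $SU(3)/SO(3)$. So $N$ can be taken to be $S^n$ or $SU(3)/SO(3)$, both of which have positive Ricci curvature.

If $M$ is spin, then $n\leq11$. For $n=5,6,7,11$ we have $\Omega_n^{\mathrm{Spin}}=0$, and we take $N=S^n$. For $n=8,9,10$, note that $BG$ is simply connected. Hence
\[
\Omega^{\mathrm{Spin}}_m(BG)=\Omega^{\mathrm{Spin}}_m\quad(m=0,1),\qquad\Omega_2^{\mathrm{Spin}}(BG)=\Omega_2^{\mathrm{Spin}}\oplus\pi_2(BG).
\]
Also, $\Omega_m^{\mathrm{Spin}}$ is generated by a torus for $m\leq2$. So $[M]$ is the sum of a class $[N_0]$ and finitely many classes $[X\times\HP^2]$ as in Lemma \ref{lem:HP}, where $N_0$ is $S^n$ or an $\HP^2$-bundle over $S^2$. The manifold $N_0$ has positive Ricci curvature, by Lemma \ref{lem:fiber} with $\psi=1$ and $v=0$ in the second case. Now Lemma \ref{lem:HP} gives $N$.
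\smallskip

\emph{Step 2: from $N$ to $M$.} Since $\gamma>\gamma_n$, Theorem \ref{thm:surgery} applies for every $3\leq q\leq n-1$. By surgeries on circles we may assume that $N$ is simply connected. Let $W^{n+1}$ be a bordism from $N$ to $M$. As in \cite{GL}, use interior surgeries to make $W$ simply connected and to kill the kernel of $w_2:\pi_2(W)\to\Z_2$. Then $\pi_2(M)\to\pi_2(W)$ is onto, so $(W,M)$ is $2$-connected. Therefore
\[
H_i(W,N)=0\quad(i\leq1),\qquad H^i(W,N)\cong H_{n+1-i}(W,M)=0\quad(i\geq n-1).
\]
The manifolds $W,N,M$ are simply connected and $\dim W\geq6$. By Smale's theorem on minimal handle decompositions (see \cite[Chapter VIII]{Ko}), $W$ is obtained from $N\times[0,1]$ by attaching handles of index $2\leq i\leq n-2$. These correspond to surgeries of codimension $n+1-i\in[3,n-1]$, so Theorem \ref{thm:surgery} completes the proof.
\end{proof}

\section{The Bakry--\'Emery theorem}\label{sec:BE}

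We call a compact manifold $U$ \emph{admissible} if it has a pair $(g,f)$ with $\Ric_f>0$ and $\II\geq0$ on $\p U$. The boundary may be empty or disconnected.

\begin{lemma}\label{lem:collar}
Let $U$ be admissible. Let $h$ be any metric and $\Sigma$ any symmetric $2$-tensor on $\p U$. Then $U$ has a pair $(g,f)$ with $\Ric_f>0$ that induces $h$ on $\p U$, and such that $\II>\Sigma$ and $f$ is constant on $\p U$.
\end{lemma}

\begin{proof}
Start from a pair $(g,f)$ as in the definition. Replace $g$ by $e^{2\eps\xi}g$, where $\p_\nu\xi=1$ and $\eps>0$ is small, to get $\II>0$. After scaling, the induced metric $h_0$ satisfies $h_0<h$. On $\p U\times[0,1]$ consider
\[
dt^2+h_0+\eta(t)(h-h_0),\qquad \eta(0)=0,\quad\eta(1)=1,\quad\eta'>0 .
\]
With respect to $\p_t$, the slices have second fundamental form $\II_t=\frac12\eta'(h-h_0)>0$. Choose $\eta'(0)$ so small that $\II_0<\II$, and $\eta'(1)$ so large that $\II_1>\Sigma$. The tensor
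\[
\D^2(t+t^2)=2\,dt^2+(1+2t)\II_t
\]
is positive definite. So for large $C$, the function $\tilde f=(1-t)f|_{\p U}+C(t+t^2)$ satisfies $\Ric_{\tilde f}>0$, and $\p_t\tilde f\geq\p_\nu f$ at $t=0$. Attach this collar to $U$ by Lemma \ref{lem:glue}(1).
\end{proof}

\begin{lemma}\label{lem:parab}
Let $k\geq3$ and $\Lambda>0$. The disc $D^k$ has a rotationally symmetric pair $(g,f)$ with $\Ric_f>0$, whose boundary is the unit round sphere and satisfies $\II>0$ and $\p_\nu f\leq-\Lambda$.
\end{lemma}

\begin{proof}
Consider the paraboloid $\{z=|x|^2/2\}\subset\R^k\times\R$, and set $w=(1+|x|^2)^{-1/2}$. Its principal curvatures $\kappa_i$ are $w^3$, once, and $w$, with multiplicity $k-1$. In a principal frame, $\D^2z$ is diagonal with entries $w\kappa_i$. The Ricci tensor is diagonal with entries
\[
\kappa_i\sum_{l\neq i}\kappa_l\geq(k-2)w\kappa_i .
\]
Hence $f=-z/2$ has $\Ric_f>0$. Restrict to $\{|x|\leq R\}$, whose boundary is strictly convex, and multiply the metric by $R^{-2}$. The boundary becomes the unit sphere, and $\p_\nu f=-\frac12R^2(1+R^2)^{-1/2}$. This tends to $-\infty$ as $R\to\infty$.
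\end{proof}

\begin{theorem}\label{thm:handles}
If $U^n$ is admissible and $U'$ is obtained from $U$ by attaching a handle of index $k\geq3$, then $U'$ is admissible.
\end{theorem}

\begin{proof}
Suppose first that $k=n$. By Lemma \ref{lem:collar}, we may assume that the attaching map is an isometry from the unit sphere, that $\II>0$, and that $f$ is constant on $\p U$. Take the disc of Lemma \ref{lem:parab} with $\Lambda\geq\max\p_\nu f$, add a constant to its function, and apply Lemma \ref{lem:glue}(1).

Now let $j=n-k\geq1$ and $S=\p U$. Write points of $\R\times\R^j$ as $(t,y)$, and let $D=S^j\cap\{t\geq-\frac12\}$. Identify the attaching region with $S^{k-1}\times D'\subset S$, where $D'\subset S^j$ is a slightly larger spherical cap.
\smallskip

\emph{Step 1: a convex collar containing a product region.} Choose a metric $g_S$ on $S$ equal to $g_{S^{k-1}}+g_{S^j}$ on $S^{k-1}\times D'$. Choose a smooth $\chi:S\to[0,1]$, supported in the interior of this set, with $\{\chi=1\}=S^{k-1}\times D$. On $S\times[1,\infty)$ define
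\[
g=d\tau^2+\chi g_{S^{k-1}}+\tau^2\big(g_S-\chi g_{S^{k-1}}\big).
\]
Over $S^{k-1}\times D$ this is the product of the unit sphere $S^{k-1}$ with a region of Euclidean $\R\times\R^j$, where $\tau^2=t^2+|y|^2$. We have
\[
\D^2(\tau^2)=2\,d\tau^2+2\tau^2\big(g_S-\chi g_{S^{k-1}}\big)\geq0 .
\]
A unit vector $\xi$ in the kernel of this form lies over $S^{k-1}\times D$ and is tangent to $S^{k-1}$. For such a vector $\Ric_g(\xi,\xi)=k-2>0$. By compactness, on any given compact subset,
\begin{equation}\label{eq:bigLambda}
\Ric_g+\D^2(\Lambda\tau^2)>0\qquad\text{for all large }\Lambda .
\end{equation}

Choose a concave nondecreasing function $R(t)$ on $[-2,\infty)$, smooth for $t>-2$. We require $R=\sqrt{4-t^2}$ for $t\leq-\frac12$, and that $R$ be a constant $R_0$ for $t\geq0$. The set $K=\{|y|\leq R(t)\}$ is smooth and convex, and it contains the closed unit ball in its interior. Define a compact set $V\subset S\times[1,\infty)$ as follows:
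\begin{itemize}
\item over the complement of $S^{k-1}\times D$, by $\tau\leq2$;
\item over $S^{k-1}\times D$, by $(t,y)\in K$ and $t\leq2$.
\end{itemize}
The two descriptions agree near $S^{k-1}\times\p D$. The boundary of $V$ consists of three parts: the inner boundary $\{\tau=1\}$, the face $S^{k-1}\times\{t=2,\ |y|\leq R_0\}$, and a remaining part. Each point of the remaining part has a neighborhood in $\{\tau=2\}$ or in $S^{k-1}\times\p K$. So $\II\geq0$ there.
\smallskip

\emph{Step 2: attaching $U$.} Apply Lemma \ref{lem:collar}, with $h$ the metric of $\{\tau=1\}$ and $\Sigma$ its second fundamental form with respect to $\p_\tau$. This gives a pair $(g_U,f_U)$ on $U$. Only now choose $\Lambda$, so large that \eqref{eq:bigLambda} holds on $V$ and $2\Lambda\geq\max\p_\nu f_U$. Equip $V$ with the function $\Lambda\tau^2$ and add a constant to $f_U$. Then Lemma \ref{lem:glue}(1) glues $U$ to $V$.
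\smallskip

\emph{Step 3: closing the face.} Near the face, $V$ is the Riemannian product of the cylinder $S^{k-1}\times[\frac32,2]$ and the flat disc $\{|y|\leq R_0\}$. The function there is $\Lambda t^2+\Lambda|y|^2$. The cylinder with the function $\Lambda t^2$ has positive Bakry--\'Emery tensor. By Lemmas \ref{lem:parab} and \ref{lem:glue}(1), we can close it at $t=2$ with a $k$-disc. This gives a disc $(P,g_P,f_P)$ with $\Ric_{f_P}>0$, which agrees with the cylinder near $t=\frac32$.

Replace the above product by $P\times\{|y|\leq R_0\}$, with the function $f_P+\Lambda|y|^2$. Its Bakry--\'Emery tensor is positive, and $\II\geq0$ on $P\times\{|y|=R_0\}$. The resulting manifold has smooth boundary and is admissible. Finally, $V$ is a collar of $S$, and the face projects along the $\tau$-lines onto the product of $S^{k-1}$ with a cap concentric with $D'$. So we have attached $D^k\times D^j$ along the given framed sphere, and the result is diffeomorphic to $U'$.
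\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BE}]
Take a handle decomposition of $M$ with one $0$-handle and no $1$-handles, and let $U$ be the union of the handles of index at most $2$. Since $n-1\geq4$, the attaching circles form a trivial link in $S^{n-1}$. Also $\pi_1SO(3)\to\pi_1SO(n-2)$ is onto. Hence $U\cong Y\times D^{n-5}$, where $Y$ is a $5$-disc with $2$-handles attached along a trivial framed link.

The boundary $X=\p Y$ is $S^4$ or a connected sum of copies of $S^2\times S^2$ and $\CP^2\#\overline{\CP^2}$. All such manifolds have metrics of positive Ricci curvature, by Sha--Yang \cite{ShY91,ShY93}. So $X\times D^{n-4}$ is admissible, with the product metric and $f=|y|^2$, $y\in D^{n-4}$.

Turning its handles upside down, $Y$ is obtained from $X\times[0,1]$ by attaching handles of index $3$ and $5$. Taking the product with $D^{n-5}$, we see that $U$ is obtained from $X\times D^{n-4}$ by attaching handles of the same indices. Therefore $M$ is obtained from $X\times D^{n-4}$ by attaching handles of index at least $3$, and Theorem \ref{thm:handles} applies.
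\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stable}]
Let $(g,f)$ be given by Theorem \ref{thm:BE}. With $\psi=e^{-f/k}$ and $v=0$, the tensor in \eqref{eq:base} is $\Ric_f-\frac1k\,df^2$. This is positive for large $k$. Apply Lemma \ref{lem:fiber} to $M\times S^k\to M$.
\end{proof}

\section{Sharpness and examples}\label{sec:sharp}

\begin{remark}[Examples without positive scalar curvature]
The manifold $K3\times K3$ is simply connected and spin, with $\hat A=4$. In dimensions $8l+1$ and $8l+2$, $l\geq1$, there are exotic spheres with $\alpha\neq0$ \cite{Hi}. None of these manifolds has a metric of positive scalar curvature. All of them have $\Ric_f>0$ by Theorem \ref{thm:BE}. For the exotic spheres, which are unions of two discs, only the first paragraph of the proof of Theorem \ref{thm:handles} is needed. By Theorem \ref{thm:class}(2), they also satisfy \eqref{eq:main} for $\frac4{n-2}<\gamma\leq\frac{n-1}{n-2}$, an interval that contains $\gamma=1$. So the comparison theorems of \cite{AX24} apply to manifolds that admit no metric of positive Ricci curvature.
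\end{remark}

\begin{remark}[The range of $\gamma$]
Simply connected spin manifolds with $\alpha\neq0$ exist in all dimensions $n\geq8$ with $n\equiv0,1,2,4\pmod 8$. By Theorem \ref{thm:class}(1), in these dimensions the constant $\frac4{n-2}$ cannot be replaced by any number smaller than $\frac{4(n-1)}{n(n-2)}=(1-\frac1n)\frac4{n-2}$. In the other dimensions $n\geq5$ the $\alpha$-invariant vanishes. There, every closed simply connected manifold satisfies \eqref{eq:main} for some metric, for every $\gamma>\gamma_n$.
\end{remark}

\begin{remark}[The codimension and the fundamental group]
Let $n\geq4$ and $\gamma\leq\frac{n-1}{n-2}$. The manifold $S^1\times S^{n-1}$ has positive scalar curvature and infinite fundamental group. So it admits neither \eqref{eq:main} nor $\Ric_f>0$, by \cite{AX24} and \cite{Lo}. Hence Theorems \ref{thm:class} and \ref{thm:BE} need a hypothesis on $\pi_1$. Moreover, $S^1\times S^{n-1}$ is obtained from $S^n$ by a surgery of codimension $n$, and also by a surgery of codimension $2$. So the range $3\leq q\leq n-1$ in Theorem \ref{thm:surgery} cannot be extended at either end.
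\end{remark}

\end{document}
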